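\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\im}{im}

\begin{document}

\title{{\bf Nearly Orthogonal Sets over Arbitrary Fields}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A set of non-self-orthogonal vectors of $\F^d$ is $k$-nearly orthogonal if there is an orthogonal pair among any $k+1$ of them. Haviv, Mattheus, Milojevi\'c, and Wigderson constructed such sets of size $d^{\delta(p)\cdot k/\log k}$ over fields of characteristic $p>0$, for all $d\ge k$. We strengthen their theorem to one that holds over every field with an absolute constant $\delta$. The size is $d^{\delta(\sqrt k+k/p)/\log k}$, where the term $k/p$ is absent in characteristic zero. For $d\ge 2^{\sqrt k}$ we obtain $d^{\delta\sqrt k}$ vectors over every field. Over the reals, where the problem goes back to Erd\H{o}s, the best previous exponent was of order $\log k/\log\log k$. In characteristic $p$ and large dimension we obtain the exponent $(\frac12-o(1))\frac{\log p}{p-1}\cdot\frac{k}{\log k}$. All these bounds hold for the bipartite variant of the problem. We also show that over $\F_p$ the exponent has order exactly $k/\log k$ for $k\le d\le k\log k$. The main ingredient is a Fourier-analytic supersaturation theorem for quadratic forms over $\F_2$.
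\end{abstract}

\section{Introduction}

Let $\F$ be a field, and equip $\F^d$ with the form $\langle u,v\rangle=\sum_i u_iv_i$. We call $u$ and $v$ orthogonal if $\langle u,v\rangle=0$, and we call $u$ non-self-orthogonal if $\langle u,u\rangle\ne0$. A set of non-self-orthogonal vectors is $k$-nearly orthogonal if there is an orthogonal pair among any $k+1$ of its members. We write $\alpha(d,k,\F)$ for the maximum size of such a set in $\F^d$. Logarithms are binary throughout.

Pairwise orthogonal non-self-orthogonal vectors are linearly independent. The Erd\H{o}s--Szekeres bound on Ramsey numbers~\cite{ES} therefore gives $\alpha(d,k,\F)<\binom{d+k}{k}$ over every field.

Erd\H{o}s asked for the value of $\alpha(d,k,\R)$. Rosenfeld~\cite{Ros} showed that $\alpha(d,2,\R)=2d$, and F\"uredi and Stanley~\cite{FS} showed that $\alpha(d,k,\R)$ can exceed $kd$. In 1999, Alon and Szegedy~\cite{AS} combined random tensor products with a theorem of Frankl and R\"odl~\cite{FR} to prove that
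\begin{equation}\label{eq:AS}
\alpha(d,k,\R)\ge d^{\Omega(\log k/\log\log k)}.
\end{equation}
To our knowledge, this exponent has not been improved since. For fixed $k$, the best upper bound is $O(d^{(k+1)/3})$, due to Balla, Letzter, and Sudakov~\cite{BLS}.

Stronger forms of near orthogonality have also been studied. For $k\ge\ell\ge1$, let $\beta(d,k,\ell,\F)$ be the maximum size of a set $\calA\subseteq\F^d$ of non-self-orthogonal vectors with the following property: from any $\ell+1$ subsets of $\calA$ of size $k+1$, disjoint or not, one can pick pairwise orthogonal vectors, one from each subset. Put $\beta(d,k,\F)=\beta(d,k,1,\F)$. Taking equal subsets, and considering the standard basis, we see that
\[\alpha(d,k,\F)\ge\beta(d,k,\ell,\F)\ge d.\]
The case $\ell=1$ was introduced by Balla~\cite{Balla}, who extended~\eqref{eq:AS} to $\beta(d,k,\R)$. The general definition is due to Nenadov and Verlinde~\cite{NV}.

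Over finite fields the problem originates in work of Codenotti, Pudl\'ak, and Resta~\cite{CPR}. Improving on Chawin and Haviv~\cite{CH}, Haviv, Mattheus, Milojevi\'c, and Wigderson~\cite{HMMW} proved that for every prime $p$ there is $\delta(p)>0$ such that every field $\F$ of characteristic $p$ satisfies
\begin{equation}\label{eq:HMMW}
\beta(d,k,\F)\ge d^{\delta(p)\cdot k/\log k}\qquad\text{for all } d\ge k\ge2.
\end{equation}
They also found sets of this size in which any $k+1$ vectors include $\ell+1$ pairwise orthogonal ones, with a constant $\delta(p,\ell)$. The two results were unified in~\cite{NV}, where the same bound is proved for $\beta(d,k,\ell,\F)$. The parameters chosen in~\cite{HMMW} give $\delta(p)=O(1/(p\log p))$. Thus these results say nothing when $p\ge k$, and they do not apply in characteristic zero.

\subsection{Our Contribution}

Our first theorem contains~\eqref{eq:HMMW} and is nontrivial over every field.

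\begin{theorem}\label{thm:uniform}
There is an absolute constant $\delta>0$ such that for every field $\F$ of characteristic $p\ge0$ and all integers $d\ge k\ge2$,
\[\beta(d,k,\F)\ge d^{\delta\cdot(\sqrt k+k/p)/\log k},\]
where $k/p$ is read as $0$ if $p=0$.
\end{theorem}

Each of the two terms in the exponent can be improved when $d$ is larger. In the first term the logarithm can be removed, even in the multipartite setting. This is our main result.

\begin{theorem}\label{thm:main}
For every integer $\ell\ge1$ there is $\delta=\delta(\ell)>0$ such that for every field $\F$ and all integers $k\ge\ell$ and $d\ge2^{\sqrt k}$,
\[\beta(d,k,\ell,\F)\ge d^{\delta\sqrt k}.\]
\end{theorem}

\noindent
For $\F=\R$, this raises the exponent of~\cite{AS,Balla} from $\log k/\log\log k$ to $\sqrt k$. The exponent in Erd\H{o}s's problem is therefore polynomial in $k$.

The second term gains a factor of $\log p$, with an explicit constant.

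\begin{theorem}\label{thm:explicit}
For every $\eps>0$ there is $C$ such that for every prime $p$, every field $\F$ of characteristic $p$, and all integers $k\ge C$ and $d\ge k^{Cp}$,
\[\beta(d,k,\F)\ge d^{(\frac12-\eps)\cdot\frac{\log p}{p-1}\cdot\frac{k}{\log k}}.\]
\end{theorem}

We complement these constructions with an upper bound.

\begin{theorem}\label{thm:upper}
For every prime $p$ there is $c=c(p)$ such that for all integers $d\ge2$ and $k\ge1$,
\[\alpha(d,k,\F_p)\le 2^{5k/p+c\cdot d/\log d}.\]
\end{theorem}

\noindent
Letting $d=k\to\infty$, Theorems~\ref{thm:uniform} and~\ref{thm:upper} show that the best constant in~\eqref{eq:HMMW} is $\delta(p)=\Theta(1/p)$. They also show that $\alpha(d,k,\F_p)=2^{\Theta(k)}$ for fixed $p$ and $k\le d\le k\log k$. At the top of this range $\binom{d+k}{k}=2^{\Theta(k\log\log k)}$, so~\eqref{eq:HMMW} cannot be strengthened to $\binom{d+k}{k}^{\delta(p)}$.

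The proofs of Theorems~\ref{thm:uniform} and~\ref{thm:main} use the random tensor products of~\cite{AS}, as do~\cite{Balla,CH,HMMW,NV}. In~\cite{HMMW,NV} the factors come from a graph with a large spectral gap. We require only that any two large sets of vectors span many orthogonal pairs. Our main technical result, Theorem~\ref{thm:quadratic}, establishes this for the vectors $((-1)^{Q(x)})_{x\in\F_2^N}$, where $Q$ is a quadratic form: a constant fraction of the pairs are orthogonal between any two sets of density $2^{-cN^2}$. The sources of the other ideas are given where they are used.

Two gaps remain. For fixed $p$ we do not improve the order $k/\log k$ of the exponent, and we do not know whether this is possible when $d$ is much larger than $k\log k$. Over $\R$, the exponent for fixed $k$ and growing $d$ now lies between $\Omega(\sqrt k)$ and $O(k)$.

\section{Sampling from Dense Graphs}\label{sec:sampling}

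This section reduces the construction of nearly orthogonal sets to a density property of a single graph.

\subsection{Dense Graphs}

The \emph{deficiency} of a random element $X$ of a finite set $\Omega$ is
\[\df(X)=\log\Big(|\Omega|\cdot\max_x\Pr[X=x]\Big)\ge0.\]
Conditioning on an event of probability $\pi$ increases it by at most $\log(1/\pi)$. If $\Omega$ is a vector space, applying a surjective linear map does not increase it.

All graphs are finite and simple. A graph is \emph{$(s,\rho)$-dense} if any two independent random vertices of deficiency at most $s$ are adjacent with probability at least $\rho$. A \emph{representation} of a graph in $\F^t$ assigns a non-self-orthogonal vector to each vertex, so that adjacent vertices receive orthogonal vectors.

\begin{theorem}\label{thm:reduction}
For every integer $r\ge2$ there is $c=c(r)>0$ with the following property. Let $G$ be a graph with a representation in $\F^t$, where $t\ge2$. Suppose that any $r$ independent random vertices of deficiency at most $s$ are pairwise adjacent with probability at least $\gamma>0$. Then for all $d\ge t$ and $k\ge r-1$,
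\[\log\beta(d,k,r-1,\F)\ge c\cdot\min(s,\gamma k)\cdot\frac{\log d}{\log t}.\]
\end{theorem}

For $r=2$ the hypothesis says that $G$ is $(s,\gamma)$-dense. For larger $r$ we use the following consequence.

\begin{corollary}\label{cor:reduction}
For all $\ell\ge1$ and $0<\rho\le1$ there is $c>0$ such that if an $(s,\rho)$-dense graph has a representation in $\F^t$, then for all $d\ge t\ge2$ and $k\ge\ell$,
\[\log\beta(d,k,\ell,\F)\ge c\cdot\min(s,k)\cdot\frac{\log d}{\log t}.\]
\end{corollary}

\begin{proof}
We show by induction on $r$ that independent random vertices $X_1,\dots,X_r$ of deficiency at most $s-r\log(2r/\rho)$ are pairwise adjacent with probability at least $2^{-r}\rho^{\binom r2}$. The case $r=1$ is trivial. For $j\ge2$, let $B_j$ be the set of vertices adjacent to $X_j$ with probability less than $\rho$. Then $\Pr[X_1\in B_j]<1/(2r)$, since otherwise conditioning $X_1$ on $B_j$ contradicts $(s,\rho)$-density. So with probability at least $1/2$, the value $x$ of $X_1$ lies in no $B_j$. For such an $x$, all of $X_2,\dots,X_r$ are adjacent to $x$ with probability at least $\rho^{r-1}$. Conditioning on this keeps them independent and raises each deficiency by at most $\log(1/\rho)$, so the induction hypothesis applies.

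Now put $r=\ell+1$. If $s\ge2r\log(2r/\rho)$, apply Theorem~\ref{thm:reduction} with $s/2$ in place of $s$. Otherwise $s$ is bounded, and $\beta(d,k,\ell,\F)\ge d$ suffices.
\end{proof}

\subsection{Samples without Transversal Cliques}

The next lemma takes the place of the container arguments of~\cite{HMMW,NV}. Its proof uses the technique of reducing correlations by conditioning, as in the work of Raghavendra and Tan~\cite{RT}.

\begin{lemma}\label{lem:sample}
Let $G,r,s,\gamma$ be as in Theorem~\ref{thm:reduction}, with $s\ge6$, and let $h\ge1$ be an integer. Draw $r$ sequences of $2h$ vertices each, all uniformly and independently. The probability that there are no $r$ pairwise adjacent vertices, one from each sequence, is at most $2^{-L_0}$, where
\[L_0=\min\Big(\frac{sh}{18},\ \frac{\gamma h^2}{3\cdot2^r}\Big).\]
\end{lemma}

\begin{proof}
We may assume that the probability is positive, say $2^{-L}$, and that $L\le sh/18$. Condition on the event in question. Let $Z_i^j$ be the $i$th vertex of the $j$th sequence, and let $Z_i=(Z_i^1,\dots,Z_i^r)$. The joint law is invariant under permutations within each sequence separately. For a variable $X$ with values in $\Omega$, write $D(X\mid Y)=\log|\Omega|-H(X\mid Y)\ge0$, where $H$ denotes entropy.

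By the chain rule, $\sum_{i=1}^{2h}D(Z_i\mid Z_{<i})=L$. The terms are nondecreasing in $i$, by symmetry and because conditioning does not increase entropy. Hence for $i\le h+1$,
\[a_i:=\sum_{j=1}^rD(Z_i^j\mid Z_{<i})\le D(Z_i\mid Z_{<i})\le L/h.\]
Let $b_i=\sum_jH(Z_i^j\mid Z_{<i})-H(Z_i\mid Z_{<i})$. Exchanging $Z_i^j$ with $Z_{i+1}^j$ in the $j$th term below, we get
\[b_i=\sum_jI(Z_i^j;Z_i^1,\dots,Z_i^{j-1}\mid Z_{<i})\le\sum_jI(Z_{i+1}^j;Z_i\mid Z_{<i})=a_{i+1}-a_i.\]
So some $i\le h$ has $b_i\le L/h^2$. By Markov's inequality we can fix a value of $Z_{<i}$ for which the conditional law $\nu$ of $Z_i$ and its marginals $\nu_j$ satisfy
\[\mathrm{KL}(\nu_j\,\|\,\text{uniform})\le\frac{3L}h\le\frac s6\quad\text{for all }j,\qquad \mathrm{KL}(\nu\,\|\,\nu_1\times\dots\times\nu_r)\le\frac{3L}{h^2}.\]

Let $f_j$ be the density of $\nu_j$ with respect to the uniform law. Since $-y\log y\le1$, the $\nu_j$-expectation of $\max(\log f_j,0)$ is at most $s/6+1\le s/3$. The set $\{\log f_j\le2s/3\}$ thus has $\nu_j$-measure at least $1/2$, and $\nu_j$ conditioned on it has deficiency at most $2s/3+1\le s$. Therefore $\nu_1\times\dots\times\nu_r$ gives measure at least $2^{-r}\gamma$ to the pairwise adjacent tuples. As $\nu$ gives them measure zero,
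\[\frac{3L}{h^2}\ge\log\frac1{1-2^{-r}\gamma}\ge2^{-r}\gamma.\qedhere\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:reduction}}

We follow~\cite{AS}, using the identity $\langle u_1\otimes\dots\otimes u_m,v_1\otimes\dots\otimes v_m\rangle=\prod_a\langle u_a,v_a\rangle$.

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Write $\beta=\beta(d,k,r-1,\F)$. Since $\beta\ge d$, we may assume that $s\ge6$ and $k\ge2r$. Let $h=\lfloor k/(2r)\rfloor$, let $L_0$ be as in Lemma~\ref{lem:sample}, and put
\[m=\Big\lfloor\frac{\log d}{\log t}\Big\rfloor,\qquad x=\frac{L_0m}{2hr},\qquad n=\lfloor h\cdot2^{x-1}\rfloor.\]
Choose $n$ independent uniform $m$-tuples of vertices. Let $v_i$ be the tensor product of the vectors representing the $i$th tuple, padded with zeros to lie in $\F^d$. Each $v_i$ is non-self-orthogonal.

Fix disjoint sets $I_1,\dots,I_r\subseteq[n]$ of size $2h$. Applying Lemma~\ref{lem:sample} to each of the $m$ independent coordinates, the probability that they have no transversal with pairwise orthogonal vectors is at most $2^{-L_0m}$. The number of choices of the sets is at most $(en/(2h))^{2hr}<2^{L_0m}$. So there is an outcome in which every choice has such a transversal.

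Any $r$ index sets of size at least $2hr$ contain disjoint subsets of size $2h$. Since $2hr\le k$, the set $\calA=\{v_1,\dots,v_n\}$ has the property defining $\beta$. Taking the index sets equal shows that no vector occurs $2hr$ times. Thus $(2hr-1)\beta\ge n$, and so $\beta\ge(n+1)/(2hr)\ge2^x/(4r)$. As $\beta\ge2$, this gives $\log\beta\ge x/(1+\log(4r))$. The theorem follows from $h\ge k/(4r)$ and $m\ge\log d/(2\log t)$.
\end{proof}

\section{Balanced Sums of Quadratic Forms}\label{sec:quadratic}

Let $\calQ_N$ be the vector space of functions $Q\colon\F_2^N\to\F_2$ of the form $Q(x)=\sum_{a\le b}q_{ab}x_ax_b$. Call $Q$ \emph{balanced} if $\sum_x(-1)^{Q(x)}=0$. Let $G_N$ be the graph on $\calQ_N$ in which two forms are adjacent if their sum is balanced. This section proves the following theorem.

\begin{theorem}\label{thm:quadratic}
There is an absolute constant $c>0$ such that $G_N$ is $(cN^2,1/8)$-dense for all sufficiently large $N$.
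\end{theorem}

The vectors $((-1)^{Q(x)})_x$ are, up to scaling, stabilizer states. It is known that a constant fraction of all pairs of stabilizer states are orthogonal~\cite{GMC}. Large sets of stabilizer states were studied, for a different property, by Karanjai, Wallman, and Bartlett~\cite{KWB}.

\subsection{Fourier Coefficients of Small Rank}

Put $t=2^N$. The characters of $\calQ_N$ are indexed by the symmetric $N\times N$ matrices $S$ over $\F_2$:
\[\chi_S(Q)=(-1)^{\sum_{a\le b}q_{ab}S_{ab}}.\]
For a random form $X$, let $\widehat X(S)=\E\,\chi_S(X)$. We have $\chi_{vv^T}(Q)=(-1)^{Q(v)}$, and the matrices $vv^T$ span the symmetric matrices. Hence $\chi_{gSg^T}(Q\circ g^{-1})=\chi_S(Q)$ for every invertible $g$, so we may change the basis of $\F_2^N$ freely. We denote the column space of $S$ by $\im S$.

For $u\in\F_2^N$, let $\partial_uQ$ be the function $x\mapsto Q(x+u)+Q(x)$. If $u$ is the last basis vector $e_N$, then $\partial_uQ=q_{NN}+\sum_{a<N}q_{aN}x_a$ and
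\begin{equation}\label{eq:split}
Q=Q'+x_N\cdot\partial_uQ,\qquad Q'\in\calQ_{N-1}.
\end{equation}
In particular $\partial_uQ$ has $t$ possible values. If $\partial_uX=\phi$ has probability $\pi>0$, and $X_\phi$ denotes $X'$ conditioned on this event, then
\begin{equation}\label{eq:def}
\df(X_\phi)\le\df(X)+\log(1/\pi)-N.
\end{equation}
We call $X$ \emph{spread} if $\Pr[\partial_uX=\phi]\le t^{-3/4}$ for all $u\ne0$ and all $\phi$.

We need two facts from linear algebra. A symmetric matrix $S$ can be written as $MCM^T$, where the columns of $M$ form a basis of $\im S$ and $C$ is invertible. Also, by Sylvester's rank inequality, for any matrix $M$ with $R$ columns and any invertible $C$,
\begin{equation}\label{eq:sylvester}
MCM^T=0\quad\Longrightarrow\quad\rk M\le R/2.
\end{equation}

We also use the following moment bound. For weights $w(S)\ge0$ and an even integer $h\ge2$,
\begin{equation}\label{eq:moment}
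\sum_Sw(S)|\widehat X(S)|\le2^{\df(X)/h}\Big(\sum_{S_1+\dots+S_h=0}\ \prod_{i=1}^hw(S_i)\Big)^{1/h}.
\end{equation}
Indeed, the left side equals $\E f(X)$ for some $f=\sum_S\pm w(S)\chi_S$. With $Q$ uniform, we have $(\E f(X))^h\le\E f(X)^h\le2^{\df(X)}\E f(Q)^h$, and expanding $f^h$ gives~\eqref{eq:moment}.

The next lemma reflects the known link between moments of stabilizer states and self-orthogonal codes (see~\cite{GNW}).

\begin{lemma}\label{lem:L1}
Let $0\le j\le4$, and let $h\ge2$ be even.
\begin{enumerate}
\item If symmetric matrices $S_1,\dots,S_h$ of rank at most $j$ sum to zero, then $\dim(\im S_1+\dots+\im S_h)\le jh/2$.
\item Every random form $X$ satisfies $\sum_{\rk S\le j}|\widehat X(S)|\le2^{\df(X)/h+16h}\cdot t^{j/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $S_i=M_iC_iM_i^T$ as above. The first item is~\eqref{eq:sylvester} for $M=[M_1|\cdots|M_h]$ and the block diagonal matrix $C$ with blocks $C_i$.

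For the second item we count the tuples in the first. Choose $jh/2$ vectors whose span contains every $\im S_i$, in at most $t^{jh/2}$ ways. Each $S_i$ is then determined by $j$ vectors of this span and a $j\times j$ matrix, which leaves at most $2^{8h+16}\le2^{16h}$ options. So there are at most $(2^{16h}t^{j/2})^h$ tuples. Now apply~\eqref{eq:moment} to the indicator of the matrices of rank at most $j$.
\end{proof}

For spread forms, the sum of squares is smaller than $t^{j/2}$ by a power of $t$. This is in the spirit of the inequalities of Ellis, Kindler, and Lifshitz~\cite{EKL} for global functions on spaces of linear maps.

\begin{lemma}\label{lem:level}
Let $c_0=2000^{-2}$ and $N\ge2000$. If $X$ is spread and $\df(X)\le c_0N^2$, then for $1\le j\le4$,
\[W:=\sum_{\rk S=j}\widehat X(S)^2\le t^{j/2-1/20}.\]
\end{lemma}

\begin{proof}
Let $h=2\lfloor N/2000\rfloor$, so that $\df(X)\le h^2$ and $h\le N/1000$. Put $K=2^{17h}$ and $\kappa=Kt^{j/2-1/4}$. We first show that every $u\ne0$ satisfies
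\begin{equation}\label{eq:local}
\sum_{\rk S=j,\ u\in\im S}\widehat X(S)^2\le\kappa.
\end{equation}
Assume that $u=e_N$. Describe $S$ by its leading $(N-1)\times(N-1)$ submatrix $S'$ and its last column $y$. If $u\in\im S$, then deleting the last row lowers the rank, so $\rk S'\le j-1$. Identify a value $\phi$ of $\partial_uX$ with its coefficient vector $(q_{aN})_{a\le N}$, and let $\pi_\phi$ be its probability. Summing over the values of positive probability,
\[\widehat X(S)=\sum_\phi\pi_\phi(-1)^{\langle\phi,y\rangle}\widehat{X_\phi}(S').\]
We use Parseval's identity in $y$, and then $|\widehat{X_\phi}|\le1$, Lemma~\ref{lem:L1}, and~\eqref{eq:def}. They bound the left side of~\eqref{eq:local} by
\[t\sum_\phi\pi_\phi^2\sum_{\rk S'\le j-1}\widehat{X_\phi}(S')^2\le Kt^{(j-1)/2}\sum_\phi\pi_\phi(t\pi_\phi)^{1-1/h}.\]
Since $t\pi_\phi\le t^{1/4}$, this proves~\eqref{eq:local}.

Next we apply~\eqref{eq:moment} with $w(S)=\widehat X(S)^2$ if $\rk S=j$ and $w(S)=0$ otherwise. Consider matrices $S_1,\dots,S_h$ of rank $j$ with sum zero. By Lemma~\ref{lem:L1}, their column spaces span a space of dimension at most $jh/2\le2h$. So for at least $h/2$ indices $i$, the space $\im S_i$ contains a nonzero vector of $\im S_1+\dots+\im S_{i-1}$. Fix a set of $h/2$ such indices, in at most $2^h$ ways. Given the earlier matrices, the total weight of the options for $S_i$ is at most $4^h\kappa$ at these indices, by~\eqref{eq:local}, and at most $W$ at the others. Hence
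\[\sum_{\rk S=j}|\widehat X(S)|^3\le2^h\big(2^h(4^h\kappa W)^{h/2}\big)^{1/h}\le K\sqrt{\kappa W}.\]
By the Cauchy--Schwarz inequality and Lemma~\ref{lem:L1},
\[W^2\le\sum_{\rk S=j}|\widehat X(S)|\cdot\sum_{\rk S=j}|\widehat X(S)|^3\le K^2t^{j/2}\sqrt{\kappa W}.\]
Thus $W^3\le K^5t^{3j/2-1/4}$. Since $K^5=2^{85h}\le t^{1/10}$, the lemma follows.
\end{proof}

\subsection{Spread Forms}

\begin{lemma}\label{lem:spread}
Let $N$ be sufficiently large, and let $X,Y$ be independent spread random forms in $\calQ_N$ of deficiency at most $c_0N^2$. Then $X+Y$ is balanced with probability at least $1/4$.
\end{lemma}

\begin{proof}
Let $T$ be the number of vectors $u$ for which $\partial_u(X+Y)$ is the constant function $1$. Such a vector is nonzero, and translation by it exchanges the zeros and the ones of $X+Y$. So it suffices to show that $\Pr[T>0]\ge1/4$, which we do by the second moment method.

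Let $r\in\{1,2\}$, and let $u_1,\dots,u_r$ be linearly independent with span $U$. Work in a basis that begins with these vectors. The conditions $\partial_{u_1}Q=\dots=\partial_{u_r}Q=1$ say that $q_{aa}=1$ and $q_{ab}=0$ for all $a\le r$ and $b>a$. They prescribe $rN-\binom r2$ coefficients, so their indicator function is
\[2^{\binom r2}t^{-r}\Big(1+\sum_S\pm\chi_S(Q)\Big),\]
where $S$ runs over the nonzero symmetric matrices that vanish once the first $r$ rows and columns are deleted.

Write such an $S$, of rank $j$, as $MCM^T$. Applying~\eqref{eq:sylvester} to $M$ with its first $r$ rows deleted gives $\dim(U\cap\im S)\ge j/2$. This conclusion does not depend on the basis. It shows that $j\le4$, and that a given $S$ of rank $j$ occurs for only $O(t^{r-j/2})$ tuples $(u_1,\dots,u_r)$.

Now substitute $Q=X+Y$, take expectations, and sum over the $t^r(1-O(1/t))$ linearly independent tuples. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:level}, the result is
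\[2^{\binom r2}+O\Big(\frac1t+\sum_{j=1}^4t^{-j/2}\sum_{\rk S=j}|\widehat X(S)\widehat Y(S)|\Big)=2^{\binom r2}+O(t^{-1/20}).\]
Two distinct nonzero vectors over $\F_2$ are linearly independent. So $\E T=1+o(1)$ and $\E[T(T-1)]=2+o(1)$, and therefore $\Pr[T>0]\ge(\E T)^2/\E T^2=1/3-o(1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:quadratic}}

If a form is not spread, we condition on a popular derivative. This costs at most two variables and lowers the deficiency by $\Omega(N)$ on average. The accounting resembles the density-restoring argument of G\"o\"os, Pitassi, and Watson~\cite{GPW}.

\begin{proof}[Proof of Theorem~\ref{thm:quadratic}]
Fix a large $N$, and let $\Lambda=c_0N^2/4$. For $n\le N$ and independent random forms $X,Y$ in $\calQ_n$, put
\[\Phi=\df(X)+\df(Y)+(N-n)N/20.\]
We claim that
\begin{equation}\label{eq:induction}
\Pr[X+Y\text{ is balanced}]\ge\frac14-\frac\Phi\Lambda.
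\end{equation}
The case $n=N$ shows that $G_N$ is $(\Lambda/16,1/8)$-dense, as required.

We prove~\eqref{eq:induction} by induction on $n$ and, for a given $n$, on the total size of the supports of $X$ and $Y$. If $\Phi\ge\Lambda$ there is nothing to prove. Otherwise $n\ge N/2$, and both deficiencies are at most $\Lambda\le c_0n^2$. If $X$ and $Y$ are both spread, Lemma~\ref{lem:spread} applies. By symmetry and a change of basis, we may thus assume that for $u=e_n$ and some $\phi$,
\[\pi:=\Pr[\partial_uX=\phi]>2^{-3n/4}.\]

If $\pi<1$, conditioning on $\partial_uX\ne\phi$ shrinks the support of $X$. By induction, the conditional probability that $X+Y$ is balanced is at least $1/4-\Phi_*/\Lambda$, where $\Phi_*=\Phi+\log\frac1{1-\pi}$.

Now let $\psi$ be a value of $\partial_uY$, of probability $\sigma_\psi>0$, and condition on $\partial_uX=\phi$ and $\partial_uY=\psi$. By~\eqref{eq:def},
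\[0\le\df(X_\phi)+\df(Y_\psi)+\frac{(N-n+2)N}{20}\le\Phi_\psi:=\Phi+\log\frac1\pi+\log\frac1{\sigma_\psi}-2n+\frac N{10}.\]
We show that the conditional probability that $X+Y$ is balanced is at least $1/4-\Phi_\psi/\Lambda$. Let $H=\{x\in\F_2^{n-1}:\phi(x)=\psi(x)\}$. Summing over the last variable in~\eqref{eq:split} gives
\[\sum_{x\in\F_2^n}(-1)^{X(x)+Y(x)}=2\sum_{x\in H}(-1)^{X_\phi(x)+Y_\psi(x)}.\]
If $H$ is empty, then $X+Y$ is always balanced. Otherwise there is an affine bijection $\iota\colon\F_2^{n'}\to H$ with $n'\in\{n-1,n-2\}$. The map $Q\mapsto Q\circ\iota+Q(\iota(0))$ is a linear surjection from $\calQ_{n-1}$ onto $\calQ_{n'}$. It sends $X_\phi$ and $Y_\psi$ to independent forms of no larger deficiency, whose sum is balanced exactly when $X+Y$ is. The induction hypothesis gives the stated bound.

It remains to average over the cases. We have $(1-\pi)\log\frac1{1-\pi}\le2\pi$ and $\sum_\psi\sigma_\psi\log(1/\sigma_\psi)\le n$. Hence, omitting the first term if $\pi=1$,
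\[(1-\pi)\Phi_*+\pi\sum_\psi\sigma_\psi\Phi_\psi\le\Phi+\pi\Big(2-\frac n4+\frac N{10}\Big)\le\Phi,\]
because $n\ge N/2$ and $N$ is large. This proves~\eqref{eq:induction}.
\end{proof}

\section{Nearly Orthogonal Sets over Arbitrary Fields}\label{sec:lower}

We now prove the three lower bounds.

\subsection{Two Orthogonality Graphs}

The first graph is essentially the one used in~\cite{HMMW}, and the estimate for it is standard.

\begin{proposition}\label{prop:modp}
For a prime $p$ and $t\ge8$, the orthogonality graph on the non-self-orthogonal vectors of $\F_p^t$ is $(t/8,1/(2p))$-dense.
\end{proposition}

\begin{proof}
For each $x\in\F_p^{t-1}$, at least one of $(x,0)$ and $(x,1)$ is a vertex. So random vertices $X,Y$ of deficiency at most $t/8$ have point probabilities at most $2^{t/8}p^{1-t}\le p^{-3t/4}$. For a $p$th root of unity $\omega\ne1$, the matrix $(\omega^{\langle x,y\rangle})_{x,y\in\F_p^t}$ has operator norm $p^{t/2}$. For independent $X,Y$ this gives $|\E\,\omega^{\langle X,Y\rangle}|\le p^{-t/4}\le1/(2p)$. Averaging over all $p$th roots of unity yields $\Pr[\langle X,Y\rangle=0]\ge1/(2p)$.
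\end{proof}

For $t$ divisible by $4$, let $H_t$ be the graph on the vectors of $\{\pm1\}^t$ whose entries have product $1$, in which two vectors are adjacent if they are orthogonal over $\R$. Sign vectors were already used in~\cite{AS}. We analyze them by hypercontractivity, as Klartag and Regev~\cite{KR} did for orthogonality on the sphere. We use Bonami's inequality~\cite[Theorem~9.21]{OD}: a real polynomial $P$ of degree $i$ satisfies $\|P\|_q\le(q-1)^{i/2}\|P\|_2$ for all $q\ge2$, under the uniform measure on $\{\pm1\}^t$.

\begin{proposition}\label{prop:hadamard}
Let $t\ge400$ be divisible by $4$, and let $a=\lfloor\sqrt t/20\rfloor$. Then $H_t$ is $(a-1,1/\sqrt{2t})$-dense.
\end{proposition}

\begin{proof}
Let $X,Y$ be independent random vertices of deficiency at most $a-1$. Their densities on $\{\pm1\}^t$ are at most $2^a\le e^a$. For $S\subseteq[t]$, write $z^S=\prod_{i\in S}z_i$ and $\widehat X(S)=\E X^S$.

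The indicator of $\sum_iz_i=0$ equals $\theta\sum_S\lambda_{|S|}z^S$, where $\theta=2^{-t}\binom t{t/2}\ge1/\sqrt{2t}$ and $\binom ti\lambda_i$ is the coefficient of $y^i$ in $(1-y^2)^{t/2}$. Thus $\lambda_0=1$, $\lambda_i=0$ for odd $i$, and $\lambda_{t-i}=\lambda_i$. For $1\le j\le t/4$,
\[|\lambda_{2j}|=\prod_{i=1}^j\frac{2i-1}{t-2i+1}\le\Big(\frac{4j}t\Big)^j,\]
and $|\lambda_{2j}|$ is nonincreasing in this range. The coefficients $\widehat X(S)$ and $\widehat Y(S)$ are unchanged when $S$ is complemented. Hence
\[\Pr[\langle X,Y\rangle=0]\ge2\theta\Big(1-\sum_{j=1}^{t/4}|\lambda_{2j}|\sum_{|S|=2j}|\widehat X(S)\widehat Y(S)|\Big).\]

For $j\le a$, let $P=\sum_{|S|=2j}\widehat X(S)z^S$ and $q=2a/j$. Then $\|P\|_2^2=\E P(X)\le e^{a/q}\|P\|_q$, so Bonami's inequality gives $\|P\|_2^2\le e^j(2a/j)^{2j}$. The same holds for $Y$. The $j$th term of the sum is therefore at most $(16ea^2/t)^j\le9^{-j}$, and these terms total at most $1/8$. By Parseval's identity, $\sum_S\widehat X(S)^2$ and $\sum_S\widehat Y(S)^2$ are at most $e^a$, so the terms with $j>a$ total at most $(4ea/t)^a\le1/8$. The probability is thus at least $\theta$.
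\end{proof}

\subsection{Proofs of Theorems~\ref{thm:uniform} and~\ref{thm:main}}

In both proofs we may assume that $k$ is large, because $\beta(d,k,\ell,\F)\ge d$.

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
If $p>0$, then $\F_p\subseteq\F$. Theorem~\ref{thm:reduction} with $r=2$ and Proposition~\ref{prop:modp} with $t=k$ give $\beta(d,k,\F)\ge d^{\Omega(k/(p\log k))}$, with an absolute implied constant. This already settles the case $p=2$.

If $p\ne2$, let $t$ be the largest power of $2$ not exceeding $k$. Then $t\ne0$ in $\F$, so the vertices of $H_t$, read in $\F^t$, form a representation of $H_t$. Theorem~\ref{thm:reduction} and Proposition~\ref{prop:hadamard} give $\beta(d,k,\F)\ge d^{\Omega(\sqrt k/\log k)}$. The larger of the available bounds proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the characteristic is not $2$. Let $N=\lfloor\sqrt k\rfloor$ and $t=2^N\le d$. Assign to $Q\in\calQ_N$ the vector $((-1)^{Q(x)})_x\in\F^t$. Its inner product with itself is $t\ne0$, and forms with a balanced sum receive orthogonal vectors. So this is a representation of $G_N$. By Theorem~\ref{thm:quadratic} and Corollary~\ref{cor:reduction},
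\[\log\beta(d,k,\ell,\F)\ge\Omega_\ell\Big(N^2\cdot\frac{\log d}N\Big)=\Omega_\ell(\sqrt k\cdot\log d).\]
In characteristic $2$, apply Corollary~\ref{cor:reduction} to the graph of Proposition~\ref{prop:modp} with $t=k\le2^{\sqrt k}\le d$, and use $k/\log k\ge\sqrt k$. This last case also follows from~\cite{NV}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:explicit}}

Here the Gram matrix is built from the indicator of orthogonality for a symplectic form. Binary symplectic spaces were related to nearly orthogonal sets by Bamberg, Bishnoi, Ihringer, and Ravi~\cite{BBIR}, and the first moment computation is akin to that of Conlon and Ferber~\cite{CF}. The rank bound is classical. It was recently used for explicit Ramsey graphs by Ihringer and Mattheus~\cite{IM} and by Verbeken~\cite{Ver}, whose exponent for that problem matches ours at $p=2$.

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
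It suffices to treat $\F=\F_p$. Let $K=k+1$, and let $B$ be a nondegenerate alternating form on $\F_p^{4K}$. Let $m$ be the largest integer with $2(4K+1)^{(p-1)m}\le d$. Put $\theta=2p^{-k/2}$ and $n=\lfloor K\theta^{-m}/18\rfloor$. Choose independent uniform vectors $x_i^a\in\F_p^{4K}$ for $i\in[n]$ and $a\in[m]$, and define
\[M_{ij}=\prod_{a=1}^m\big(1-B(x_i^a,x_j^a)^{p-1}\big).\]
This entry is $1$ if $B(x_i^a,x_j^a)=0$ for all $a$, and $0$ otherwise. So $M$ is symmetric with unit diagonal. Expanding the product shows that $\rk M\le(4K+1)^{(p-1)m}\le d/2$. Over any field, a symmetric matrix with a nonzero diagonal entry is congruent to a diagonal matrix~\cite{Albert}, and every element of $\F_p$ is a sum of two squares. Hence $M$ is the Gram matrix of some vectors $v_1,\dots,v_n\in\F_p^d$.

Fix $I_1,I_2\subseteq[n]$ of size $K$, and let $b=|I_1\cup I_2|$. The pairs $\{i,j\}$ with $i\in I_1$, $j\in I_2$, and $i\ne j$ form a graph of minimum degree at least $k$, which has $f\ge bk/2$ edges. For a fixed $a$, we bound the probability that $B(x_i^a,x_j^a)=0$ on all these edges. Expose the $b$ vectors in order, and prescribe the set $R$ of indices whose vector lies in the span of the earlier ones. Each index of $R$ contributes a factor of at most $p^{2K}/p^{4K}=p^{-2K}$. The vectors outside $R$ are linearly independent, so each edge disjoint from $R$ contributes a factor of $1/p$. At most $2K|R|$ edges meet $R$. Summing over $R$, the probability is at most $2^bp^{-f}\le\theta^b$.

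There are at most $3^b\binom nb\le(9n/K)^b$ pairs $(I_1,I_2)$ with union of size $b$. The expected number of pairs for which $M$ has no zero in $I_1\times I_2$ is thus at most
\[\sum_{b\ge K}(9n\theta^m/K)^b\le\sum_{b\ge K}2^{-b}<1.\]
Fix an outcome with no such pair. Taking $I_1=I_2$ shows that no vector occurs $K$ times among the $v_i$. So $k\cdot\beta(d,k,\F_p)\ge n$, and therefore
\[\beta(d,k,\F_p)\ge\frac{n+1}K\ge\frac1{18}\Big(\frac{p^{k/2}}2\Big)^m.\]
As $C\to\infty$ we have $m=(1-o(1))\frac{\log d}{(p-1)\log k}$, uniformly in $p$, and the theorem follows.
\end{proof}

\section{An Upper Bound over Prime Fields}\label{sec:upper}

We prove Theorem~\ref{thm:upper} by combining the Erd\H{o}s--Szekeres recursion with a rank reduction that Bhowmick, Dvir, and Lovett~\cite{BDL} used for matching vector families.

\subsection{Approximate Duality}

The following statement combines the Balog--Szemer\'edi--Gowers theorem (see~\cite{TV}) with the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners, and Tao~\cite{GGMT}.

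\begin{theorem}[\cite{GGMT,TV}]\label{thm:PFR}
For every prime $p$ there is $C$ with the following property. Let $K\ge2$, and let $A\subseteq\F_p^r$ be a nonempty set with at least $|A|^3/K$ solutions to $a-a'=b-b'$. Then there is a subspace $H$ with $|H|\le|A|$, one of whose cosets contains at least $K^{-C}|A|$ elements of $A$.
\end{theorem}

The next lemma is due to Ben-Sasson, Lovett, and Ron-Zewi~\cite{BLR} for $p=2$ and to~\cite{BDL} in general, who derived it from what was then a conjecture. We reproduce their argument because we need it for arbitrary distributions.

\begin{lemma}\label{lem:duality}
For every prime $p$ there is $c_1>0$ with the following property. Let $r\ge2$, and let $X,Y$ be independent random vectors of $\F_p^r$ with $|\E\,\omega^{\langle X,Y\rangle}|\ge1/(2p)$ for a $p$th root of unity $\omega\ne1$. Then there are sets $A,B$ such that $\Pr[X\in A]$ and $\Pr[Y\in B]$ are at least $2^{-c_1r/\log r}$ and $\langle x,y\rangle$ is constant on $A\times B$.
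\end{lemma}

\begin{proof}
Implied constants may depend on $p$. We may assume that $r$ is large, since otherwise singletons suffice. Call a number \emph{substantial} if it is at least $2^{-O(r/\log r)}$. Let $g(z)=\E\,\omega^{\langle z,Y\rangle}$. Put $\gamma_0=1/(4p)$, $\gamma_{i+1}=\gamma_i^2/2$, and $J=\lfloor\frac12\log r\rfloor$, so that $\prod_{i\le J}\gamma_i\ge2^{-O(\sqrt r)}$.

For $0\le i\le J$ we construct random vectors $X_i$ with $\E|g(X_i)|\ge2\gamma_i$, starting from $X_0=X$. Given $X_i$, we have $\Pr[|g(X_i)|\ge\gamma_i]\ge\gamma_i$. Discard the points of probability below $\gamma_ip^{-r}/2$, and split the rest dyadically by probability. This gives a set $A_i$ on which $|g|\ge\gamma_i$ and the point probabilities of $X_i$ agree up to a factor of $2$, with $\theta_i:=\Pr[X_i\in A_i]=\Omega(\gamma_i/r)$. Let $X_{i+1}=a-a'$ for independent uniform $a,a'\in A_i$. For suitable complex numbers $\zeta_a$ of modulus $1$,
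\[\gamma_i^2\le\big|\E_Y\E_a\zeta_a\omega^{\langle a,Y\rangle}\big|^2\le\E_Y\big|\E_a\zeta_a\omega^{\langle a,Y\rangle}\big|^2\le\E|g(X_{i+1})|,\]
so the construction continues.

Some $i<J$ has $|A_{i+1}|\le p^{r/J}|A_i|$. By the Cauchy--Schwarz inequality, $A_i$ has at least $\theta_{i+1}^2|A_i|^4/|A_{i+1}|$ solutions to $a-a'=b-b'$. Theorem~\ref{thm:PFR} gives a subspace $H$ with $|H|\le|A_i|$ and a coset $z_0+H$ that contains a substantial fraction of $A_i$.

If a coset of $H$ contains a fraction $\phi$ of $A_j$, then $X_j$ lies in it with probability at least $\phi\theta_j/2$. For $j\ge1$, fixing $a'$ shows that some coset contains at least this fraction of $A_{j-1}$. Descending to $j=0$, we find that $X$ lies in some coset $x_0+H$ with substantial probability. Next, for an independent copy $Y'$ of $Y$,
\[\gamma_i^2\,|A_i\cap(z_0+H)|\le\sum_{z\in z_0+H}|g(z)|^2\le|H|\cdot\Pr[Y-Y'\in H^\perp].\]
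So $Y$ lies in some coset $y_0+H^\perp$ with substantial probability. On these two cosets, $\langle x,y\rangle=\langle x,y_0\rangle+\langle x_0,y\rangle-\langle x_0,y_0\rangle$. Restricting to the most likely values of $\langle X,y_0\rangle$ and $\langle x_0,Y\rangle$ costs a factor of $p$ on each side and completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Consider the symmetric matrices over $\F_p$ of rank at most $r$ that have no zero on the diagonal and have a zero in every principal submatrix of order $k+1$. Let $n(r,k)$ be their maximum order, with $n(r,0)=0$. Passing to Gram matrices gives $\alpha(d,k,\F_p)\le n(d,k)$. A set of equal rows spans a principal submatrix without zeros, so $n(r,k)\le kp^r$.

Let $r\ge6$ and $k\ge1$, and let $M$ be such a matrix of order $n=n(r,k)$. Suppose first that at most a $3/(2p)$ fraction of its entries are zero. Then some row $i$ has at least $(1-\frac3{2p})n\ge2^{-4/p}n$ nonzero entries. Restricting $M$ to their positions other than $i$ gives
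\begin{equation}\label{eq:case1}
n(r,k)\le2^{4/p}\big(n(r,k-1)+1\big).
\end{equation}

Otherwise, write $M_{ij}=\langle x_i,y_j\rangle$ with $x_i,y_j\in\F_p^r$, and let $X=x_i$ and $Y=y_j$ for independent uniform $i,j$. Since $\Pr[\langle X,Y\rangle=0]>3/(2p)$, some $p$th root of unity $\omega\ne1$ satisfies $|\E\,\omega^{\langle X,Y\rangle}|\ge1/(2p)$. By Lemma~\ref{lem:duality}, there are index sets $I,J$ of size at least $2^{-c_1r/\log r}n$ such that $M$ has a constant value $b$ on $I\times J$. Form the matrix whose rows and columns are indexed by the disjoint union of $I$ and $J$, with entries $M_{ij}-b$. It is block diagonal and has rank at most $r+1$. So the principal submatrix of $M$ on $I$ or on $J$ has rank at most $(r+3)/2\le3r/4$, and
\begin{equation}\label{eq:case2}
n(r,k)\le2^{c_1r/\log r}\cdot n(\lfloor3r/4\rfloor,k).
\end{equation}

Define $F(r)=p^5$ for $r\le5$ and $F(r)=2^{c_1r/\log r}F(\lfloor3r/4\rfloor)$ for $r\ge6$. One of~\eqref{eq:case1} and~\eqref{eq:case2} holds whenever $r\ge6$ and $k\ge1$, so induction on $r+k$ gives $n(r,k)\le k\cdot2^{4k/p}F(r)$. Finally, $k\le p\cdot2^{k/p}$ and $\log F(d)=O_p(d/\log d)$, which proves the theorem.
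\end{proof}

\end{document}
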